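\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage[hidelinks]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sz}{\operatorname{size}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\rt}{\mathsf{root}}
\newcommand{\stp}{\mathsf{stop}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Weighted \texorpdfstring{$k$}{k}-server on Arbitrary Metrics:\\ A Polylogarithmic Dependence on the Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the \textit{weighted $k$-server problem}, a server pays its weight for every unit of distance it travels. The problem was recently shown to be competitive on all metric spaces, but the known weight-independent guarantee is a tower of exponentials in $k$. In terms of the ratio $W$ between the largest and the smallest weight, the best known guarantee on general metrics is linear in $W$, and it comes from ignoring the weights.

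We show that randomization makes the dependence on $W$ polylogarithmic. On every metric space there is a randomized algorithm with competitive ratio $O(k\log^3k\,\log^4(kW))$, regardless of the number of points and the aspect ratio. We also prove a lower bound of $\Omega(k\log W/\log\log W)$ for $k^6\le W\le2^{2^{k/4}}$, which holds already on uniform metrics. Throughout this range, the optimal randomized competitive ratio is therefore $k\cdot(\log W)^{\Theta(1)}$. The upper bound is obtained by a minimax argument and a decomposition into two tasks: describing an offline server by a short list of labels, and following a hidden sequence of such lists online. It extends to the generalized $k$-server problem.
\end{abstract}

\section{Introduction}\label{sec:intro}

In the $k$-server problem of Manasse, McGeoch and Sleator~\cite{MMS90}, $k$ identical servers move in a metric space. Points are requested one at a time, and some server has to reach each request before the next one is revealed. The cost is the total distance travelled. An online algorithm is $\alpha$-competitive if its expected cost is at most $\alpha$ times the offline optimum $\OPT$, plus a constant that does not depend on the requests. For randomized algorithms we always consider an oblivious adversary.

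The competitive ratio of this problem is now known. Koutsoupias and Papadimitriou~\cite{KP95} proved that the work function algorithm is $(2k-1)$-competitive, and Coester, Koutsoupias and Zbysi\'nski~\cite{CKZ26} obtained the optimal deterministic ratio $k$. The randomized ratio is $\Theta(\log^2k)$, by the lower bound of Bubeck, Coester and Rabani~\cite{BCR23} and a recent preprint of OpenAI~\cite{OAI26}.

\subsection{Weighted \texorpdfstring{$k$}{k}-server}

In the weighted $k$-server problem~\cite{New91,FR94}, the servers have weights $w_1,\ldots,w_k$, and server $i$ pays $w_i$ per unit of distance. We scale the weights to lie in $[1,W]$. An algorithm that ignores the weights loses a factor $W$. This gives the ratio $kW$ deterministically and $O(W\log^2k)$ with randomization.

Most research has aimed at bounds that do not depend on $W$, starting with uniform metrics. There the deterministic ratio is doubly exponential in $k$, by results of Fiat and Ricklin~\cite{FR94} and Bansal, Eli\'a\v{s} and Koumoutsos~\cite{BEK17}. Ayyadevara and Chiplunkar~\cite{AC21} proved a randomized lower bound of $\Omega(2^k)$. Ayyadevara, Chiplunkar and Sharma~\cite{ACS24} conjectured a randomized upper bound of $2^{\poly(k)}$, on the grounds that randomization tends to help exponentially in server problems, and they split this task into two subproblems. Bijoy, Mondal and Chiplunkar~\cite{BMC26} proved the conjecture, and Hwang~\cite{Hwa26} improved the ratio to $20^k$.

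Beyond uniform metrics, only the case $k=2$ was understood~\cite{SS06}, and the authors of~\cite{ACS24} closed their paper with this question. Faghfoor Maghrebi and Zhang~\cite{FZ26} have since handled $k=3$, and they obtained the ratio $2^{O(k^2)}$ for the weights $(1,\ldots,1,W)$. Bienkowski~\cite{Bie26} and Celli et al.~\cite{CCC26} then proved that a ratio depending only on $k$ is possible on all metrics. Their results hold for the \textit{generalized $k$-server problem}~\cite{KT04}, in which every server has its own metric space. The ratio in~\cite{CCC26} is a tower of exponentials of height $k+O(1)$. The same paper proves tower lower bounds for deterministic weighted $k$-server and for randomized generalized $k$-server.

These results say little about weights of moderate size. If $W=k^{10}$ or $W=2^k$, the best guarantee on general metrics is still, to our knowledge, the one that ignores the weights. Deterministic algorithms cannot do much better in terms of $W$: their ratio can be $\Omega(W/\log W)$ with only $O(\log W)$ servers (Remark~\ref{rem:det}). We ask whether the exponential gain from randomization, which motivated~\cite{ACS24}, is available here on every metric.

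\subsection{Our Contributions}

We answer this question affirmatively. Throughout, $k\ge2$ and logarithms are to base two.

\begin{restatable}{theorem}{thmupper}\label{thm:upper}
On every metric space and for all weights in $[1,W]$, the weighted $k$-server problem has a randomized algorithm with competitive ratio $O(k\log^3k\,\log^4(kW))$.
\end{restatable}

Thus the ratio is $k\cdot\operatorname{polylog}k$ for polynomially bounded weights, and it is always polynomial in $k$ and the bit length of the weights. The bound $2^{\poly(k)}$ conjectured in~\cite{ACS24} for uniform metrics holds on \emph{all} metrics as long as $W\le2^{2^{\poly(k)}}$. Both the factor $k$ and a power of $\log W$ are necessary, and they are necessary simultaneously.

\begin{restatable}{theorem}{thmlower}\label{thm:lower}
Let $k$ be sufficiently large and let $k^6\le W\le2^{2^{k/4}}$. There are weights in $[1,W]$ and a finite uniform metric on which every randomized algorithm for weighted $k$-server has competitive ratio $\Omega(k\log W/\log\log W)$.
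\end{restatable}

In this range the worst-case randomized ratio is therefore $k\cdot(\log W)^{\Theta(1)}$, and general metrics are harder than uniform ones by at most a power of $\log W$. We prove Theorem~\ref{thm:lower} in Appendix~\ref{sec:lower}.

Theorem~\ref{thm:upper} follows from a statement about generalized $k$-server. There, server $i$ starts at a point $\sigma^i_0$ of its own space $(M_i,d_i)$. A request $\sigma_t=(\sigma_t^1,\ldots,\sigma_t^k)$ is served if some server $i$ is at $\sigma_t^i$. A \textit{guide} for server $i$ is a deterministic online algorithm for the ordinary $m$-server problem in $M_i$. It starts with all its servers at $\sigma_0^i$ and is run on $\sigma^i_1,\sigma^i_2,\ldots$. We denote its cost by $G_i$.

\begin{restatable}{theorem}{thmgeneral}\label{thm:general}
Let $m\ge1$ and $0<\eps\le1/2$. For any metric spaces and any guides with $m$ servers each, generalized $k$-server has a randomized algorithm whose expected cost on every request sequence is at most
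\[O\bigl(k\log^3k\,\log^4(km/\eps)\bigr)\cdot\Bigl(\OPT+\eps\sum_{i=1}^kG_i\Bigr).\]
\end{restatable}

The guides may be far more expensive than $\OPT$, since the price of discounting them is only polylogarithmic in $1/\eps$. For $m=1$, the sum $\sum_iG_i$ is the length of the path traced by the requests.

By the minimax theorem, we may assume that the requests come from a known distribution. The optimal solution is then a hidden random process, and the algorithm knows its conditional law given the requests so far. We decompose the task of tracking this process into two parts.

\paragraph*{Describing a hidden server.} We describe the position of one offline server by $O(\log(m/\eps))$ labels. Each label locates the server relative to an approximate median of the positions that agree with the preceding labels. A median is never far from a small region holding most of the probability. So each label reduces the probability by a constant factor, no matter how many distance scales it skips. This is why the aspect ratio does not appear in our bounds.

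\paragraph*{Following a hidden code.} Given a hidden sequence of short lists of labels, we produce a similar sequence online. Its conditional law is at most a constant times that of the hidden sequence. Its cost is larger by a factor that is roughly the number of bits in one list.

\medskip
Section~\ref{sec:comp} composes the two parts. It merges the $k$ descriptions into a single code and loses only $O(\log^2k)$ in the distances. The two parts themselves are solved in Sections~\ref{sec:describe} and~\ref{sec:follow}.

Several ideas come from earlier work. Minimax together with the conditional law of the optimum is the framework of Kesselheim et al.~\cite{KMPS26}. Celli et al.~\cite{CCC26}, whose work is the closest to ours, apply it to generalized $k$-server and also encode the probable positions of each server in an ultrametric. To handle positions of probability $\theta$ they use a pool of size exponential in $1/\theta$, whereas our losses are polylogarithmic in $1/\theta$. Our random partitions use Bartal's ball carving~\cite{Bar96}; see also~\cite{Fil19}. Codes that depend on the history of a path are in the spirit of the multi-embeddings of Bartal and Mendel~\cite{BM04}. The potential in Section~\ref{sec:follow} is a Bayesian counterpart of the entropic regularizers of~\cite{BCLL21,CL22,BCR22}. In particular, scaling learning rates by code lengths is an idea of Coester and Lee~\cite{CL22}.

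\section{Preliminaries}\label{sec:prelim}

Until the proof of Theorem~\ref{thm:upper}, we work in the setting of Theorem~\ref{thm:general}. We may assume that a guide does not move when it already covers the request, because postponing its moves does not increase its cost.

\subsection{Scenarios and Hidden Solutions}

Call a solution \textit{lazy} if it answers each request by sending a single server to its requested point, possibly over distance zero. By the triangle inequality, every solution can be made lazy, online, at no extra cost.

\begin{definition}[Scenario]
A \textit{scenario} is a random request sequence $(\sigma_1,\ldots,\sigma_T)$ that takes finitely many values and whose distribution is known to the algorithm. We write $\F_t$ for the information in the first $t$ requests. An object indexed by $t$ is \textit{adapted} if it is determined by $\F_t$. It is \textit{hidden} if it is allowed to depend on the whole sequence.
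\end{definition}

For each sequence of a scenario we fix a lazy optimal solution. We write $i_t$ for the server that it uses at time $t$, and $\OPT_i$ for the distance travelled by server $i$.

\begin{lemma}\label{lem:minimax}
Let $f=C\cdot(\OPT+\eps\sum_iG_i)$ for some $C>0$. Suppose that every scenario admits a randomized online algorithm with expected cost at most $\E[f]$. Then a single randomized online algorithm has expected cost at most $f$ on every request sequence.
\end{lemma}

\begin{proof}
Let $\Sigma$ be a finite set of sequences. Repeating the last request does not change $f$, so we can pad them to a common length. For every distribution on $\Sigma$, some lazy deterministic algorithm has $\E[\mathrm{cost}-f]\le0$. There are finitely many lazy algorithms on $\Sigma$. By the minimax theorem, some mixture of them has expected cost at most $f$ on each member of $\Sigma$.

Lazy deterministic algorithms are maps from finite request sequences to $[k]$. They form a compact product space, on which the cost of serving a fixed sequence is continuous. The regular probability measures on this space are weak-$*$ compact, and each sequence imposes a closed condition on them. Any finitely many of these conditions can be met, and hence so can all of them.
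\end{proof}

\subsection{The Two Tasks}

A description of a server uses a fixed countable rooted tree. Each non-root node $v$ has a size, which is an integer power of two, and sizes strictly decrease away from the root.

\begin{definition}[Description]\label{def:description}
A \textit{$(D,N)$-description} of server $i$ consists of the following objects for each $t$:
\begin{itemize}
\item an adapted subtree $O_t$ of \textit{open} nodes, which contains the root, has depth at most $D$, and has at most $N$ non-root nodes;
\item an adapted point $c_t(v)\in M_i$ for every $v\in O_t$;
\item a hidden node $y_t\in O_t$.
\end{itemize}
They must satisfy three conditions.
\begin{enumerate}
\item $O_0=\{\rt\}$ and $c_0(\rt)=\sigma_0^i$.
\item If $w\in O_t$ has parent $v$, then $d_i(c_t(w),c_t(v))\le3\sz(w)$.
\item If $i_t=i$, then $c_t(y_t)=\sigma_t^i$.
\end{enumerate}
Let $A_t$ be the set of non-root nodes on the path from the root to $y_t$. The \textit{switching cost} at time $t$ is $\sum_{v\in A_t\sd A_{t-1}}\sz(v)$. The \textit{drift} at time $t$ is the sum of $d_i(c_{t-1}(v),c_t(v))$ over $v\in(A_t\cup\{\rt\})\cap O_{t-1}$.
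\end{definition}

\begin{restatable}[Description Lemma]{lemma}{lemdescribe}\label{lem:describe}
In every scenario, each server $i$ has a $(D,N)$-description with $D=O(\log(m/\eps))$ and $N=O(Dm/\eps)$. Its expected total switching cost and drift are $O(\log^2(m/\eps))\cdot\E[\OPT_i+\eps G_i]$.
\end{restatable}

For the second task, consider an alphabet in which every symbol $u$ has a size and an integer length $|u|\ge1$. A special symbol $\stp$ has size $0$ and length $1$. All other symbols have positive size.

\begin{definition}[Codes]\label{def:codes}
A \textit{code} is a finite sequence of symbols that contains $\stp$ exactly once, at its end, and in which each symbol has at most half the size of its predecessor. For distinct codes, $\dist(\pi,\pi')$ is the larger size of the two symbols in the first position where they differ. For equal codes it is $0$.

Let $K\ge2$. A hidden sequence of codes $\pi_0=(\stp),\pi_1,\ldots,\pi_T$ is \textit{$(\Lambda,K)$-sparse} if the following holds for all $t$. The lengths of the symbols of $\pi_t$ add up to at most $\Lambda$, and $\sum_uK^{-|u|}\le1/\Lambda$, where $u$ ranges over the symbols that appear in $\pi_t$ with positive probability given $\F_t$.
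\end{definition}

\begin{restatable}[Following Lemma]{lemma}{lemfollow}\label{lem:follow}
For every $(\Lambda,K)$-sparse sequence $(\pi_t)$, a randomized online algorithm outputs codes $\tau_0=\pi_0,\tau_1,\ldots,\tau_T$ such that
\[\Pr[\tau_t=\pi\mid\F_t]\le e^3\Pr[\pi_t=\pi\mid\F_t]\quad\text{for all $t$ and $\pi$,}\]
and $\E\sum_t\dist(\tau_{t-1},\tau_t)\le O(\Lambda\log K)\cdot\E\sum_t\dist(\pi_{t-1},\pi_t)$.
\end{restatable}

\section{The Composition}\label{sec:comp}

In this section we derive Theorems~\ref{thm:general} and~\ref{thm:upper} from the two lemmas. Fix a scenario, and take a $(D,N)$-description of every server from Lemma~\ref{lem:describe}. We mark the objects belonging to server $i$ with a superscript $i$.

\paragraph*{Tokens.} When a non-root node of server $i$ enters $O_t^i$, it receives a \textit{slot} in $[2N]$, which it keeps while it stays open. We choose the slots in an adapted way so that the nodes of $O^i_{t-1}\cup O^i_t$ have distinct slots. For $j\in\mathbb Z$, let
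\[T_t^j=\{(i,\text{slot of }v):\ i\in[k],\ v\in A_t^i,\ \sz(v)=2^j\}.\]
Then $|T^j_t|\le k$ and $\sum_j|T_t^j|\le kD$. Put $n_t^j=\sum_{s\le t}|T_s^j\sd T_{s-1}^j|$. By the choice of slots, the total switching cost of all the descriptions is $\sum_j2^jn_T^j$.

\paragraph*{Snapshots.} Distances between configurations are sums over the servers, whereas $\dist$ sees only the largest difference. To avoid losing a factor $k$ here, we also record the sets $T_t^j$ approximately at larger scales. Let $T_t^{j,0}=T_t^j$. For $b\ge1$, the set $T_t^{j,b}$ is initially empty, and it is refreshed exactly when $\lfloor n_t^j/2^b\rfloor$ changes. A refresh sets it to $T_t^j$ if $|T_t^j|\ge2^{b+1}$, and to $\emptyset$ otherwise. At any time, fewer than $2^b$ changes have occurred since the last refresh. Hence, for all $b\ge0$,
\begin{equation}\label{eq:snap}
|T_t^{j,b}\sd T_t^j|\le3\cdot2^b\qquad\text{and}\qquad|T_t^{j,b}|\le2|T_t^j|.
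\end{equation}
For $b>B:=\lfloor\log k\rfloor$, the set $T_t^{j,b}$ is always empty.

\paragraph*{Codes.} Let $U=\{0,\ldots,B\}\times[k]\times[2N]$. Besides $\stp$, the symbols are the pairs $(h,X)$ with $h\in\mathbb Z$ and $\emptyset\ne X\subseteq U$. Such a symbol has size $2^h$ and length $|X|$. Let
\[X_t^h=\{(b,i,a):(i,a)\in T_t^{h-b,b}\}.\]
The code $\pi_t$ lists the pairs $(h,X_t^h)$ with $X_t^h\neq\emptyset$ in decreasing order of $h$, followed by $\stp$.

Call a code \textit{possible at time $t$} if it equals $\pi_t$ with positive probability given $\F_t$. Together with $\F_t$, a possible code $\pi$ determines the sets $T_t^j$, and hence the nodes $y_t^1,\ldots,y_t^k$. It thus determines the configuration $Y_t(\pi)=(c^i_t(y^i_t))_{i\in[k]}$ and the total drift $\Delta_t(\pi)$ of all servers at time $t$. By condition~3 of Definition~\ref{def:description}, $Y_t(\pi)$ serves $\sigma_t$.

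\begin{lemma}\label{lem:codes}
The codes have the following properties.
\begin{enumerate}
\item They are $(\Lambda,K)$-sparse for $\Lambda=2kD(B+1)+1$ and $K=4\Lambda|U|^2$.
\item $\sum_t\dist(\pi_{t-1},\pi_t)$ is at most $B+1$ times the total switching cost.
\item If $\pi$ is possible at time $t-1$ and $\pi'$ is possible at time $t$, then moving from $Y_{t-1}(\pi)$ to $Y_t(\pi')$ costs at most $O(\log k)\cdot\dist(\pi,\pi')+\Delta_t(\pi')$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bound on the total length follows from~\eqref{eq:snap}. If $X_t^h\ne\emptyset$, then~\eqref{eq:snap} also shows that some open node has size $2^{h-b}$ with $0\le b\le B$. Given $\F_t$, this leaves at most $kN(B+1)\le|U|$ values of $h$. The sum in Definition~\ref{def:codes} is therefore at most
\[\frac1K+|U|\sum_{n\ge1}\Bigl(\frac{|U|}K\Bigr)^n\le\frac{1+2|U|^2}{K}\le\frac1\Lambda.\]

The distance between two distinct codes is $2^h$ for the largest $h$ at which their sets $X^h$ differ. The set $T^{j,b}$ changes at most $n_T^j/2^b$ times, and it affects only $h=j+b$. Summing $2^{j+b}\cdot n_T^j/2^b$ over $j$ and $0\le b\le B$ gives the second claim.

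For the third claim, let $T^j$ and $T'^j$ be the token sets of $\pi$ and $\pi'$. Let $A^i$ and $A'^i$ be the corresponding sets of nodes. Slots are distinct on $O_{t-1}^i\cup O_t^i$, so the nodes in the sets $A^i\sd A'^i$ have total size $Q=\sum_j2^j|T^j\sd T'^j|$. If $\pi=\pi'$, then $Q=0$. Otherwise let $\dist(\pi,\pi')=2^h$. For $j>h$ we have $T^j=T'^j$. For $j\le h$, the two snapshots with $b=h+1-j$ agree, and~\eqref{eq:snap} gives $|T^j\sd T'^j|\le12\cdot2^{h-j}$. Hence
\[Q\le\sum_{j\le h}2^j\min\{12\cdot2^{h-j},2k\}=O(2^h\log k).\]
Now let $v$ be the last common node of the two root paths of server $i$. Move this server along the old path up to $c^i_{t-1}(v)$, then to $c^i_t(v)$, and then down the new path. By condition~2 of Definition~\ref{def:description}, the total cost for all servers is at most $3Q+\Delta_t(\pi')$.
\end{proof}

\thmgeneral*

\begin{proof}
By Lemma~\ref{lem:minimax}, it suffices to treat a scenario. Apply Lemma~\ref{lem:follow} to $(\pi_t)$. The code $\tau_t$ is possible at time $t$, so the algorithm can serve $\sigma_t$ by moving to $Y_t(\tau_t)$. The function $\Delta_t$ is adapted and nonnegative, so $\E\,\Delta_t(\tau_t)\le e^3\,\E\,\Delta_t(\pi_t)$. By Lemmas~\ref{lem:follow} and~\ref{lem:codes}, the expected cost is at most
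\[O(\log k)\cdot O(\Lambda\log K)\cdot(B+1)\cdot\E[\text{switching cost}]+e^3\,\E[\text{drift}].\]
Let $\lambda=\log(km/\eps)$. Then $\Lambda=O(k\lambda\log k)$ and $\log K=O(\lambda)$. By Lemma~\ref{lem:describe}, both expectations are $O(\lambda^2)\cdot\E[\OPT+\eps\sum_iG_i]$. The theorem follows.
\end{proof}

\thmupper*

\begin{proof}
Let $(M,d)$ be the metric, and put $(M_i,d_i)=(M,w_id)$. As the guide for server $i$, use the unweighted work function algorithm with $m=k$ servers. It is $(2k-1)$-competitive on every metric~\cite{KP95}. The unweighted optimum is at most $\OPT$, because all weights are at least $1$. Hence $G_i\le W((2k-1)\OPT+b_0)$, where $b_0$ depends only on the initial configuration. For $\eps=1/(2k^2W)$ we get $\eps\sum_iG_i\le\OPT+b_0$, and Theorem~\ref{thm:general} applies.
\end{proof}

\section{Describing a Hidden Server}\label{sec:describe}

In this section we prove Lemma~\ref{lem:describe}. We first use the guide to give the requests a low-dimensional geometry (Section~\ref{sec:struct}). We then construct the description (Section~\ref{sec:construction}) and bound its cost (Section~\ref{sec:analysis}).

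\subsection{Structural Results}\label{sec:struct}

Fix a server $i$, and let $G(t)$ be the cost of its guide on the first $t$ requests. We attach a slow clock to the requests. Let
\[z_t=(\sigma^i_t,\ \eps G(t))\in M_i\times\mathbb R,\qquad Z_t=\{z_0,\ldots,z_t\},\]
and give $M_i\times\mathbb R$ the metric $\rho((p,a),(p',a'))=d_i(p,p')+|a-a'|$.

\begin{lemma}\label{lem:packing}
Let $\delta>0$. A set of points of $Z_T$ with pairwise distances greater than $\delta/4$ has at most $9m/\eps$ points in any ball of radius $\delta/2$.
\end{lemma}

\begin{proof}
For the points $z_s$ in the ball, the values $G(s)$ lie in an interval of length $\delta/\eps$. Cut it into $\lceil8/\eps\rceil$ pieces of length at most $\delta/8$. Suppose that $G(s)$ and $G(s')$ lie in the same piece, and that the same guide server covers requests $s$ and $s'$. Then $\rho(z_s,z_{s'})\le(1+\eps)\delta/8\le\delta/4$. So each piece accounts for at most $m$ points of the set.
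\end{proof}

Next we partition the points online into cells of diameter at most $\delta$. An arriving point becomes a \textit{seed} if it is more than $\delta/4$ away from all earlier seeds. Put $n=9m/\eps$ and $\xi=4\ln(2n+1)/\delta$. Every seed draws an independent radius $R\in[\delta/4,\delta/2]$ with density proportional to $e^{-\xi R}$. A point joins the cell of the earliest seed whose ball contains it. The cell of a point is determined when the point arrives, and it never changes.

\begin{lemma}\label{lem:partition}
For a fixed request sequence, two points $z,z'\in Z_T$ lie in different cells with probability at most $2\xi\rho(z,z')$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:packing}, at most $2n$ seeds can capture $z$ or $z'$. On its support, the density of $R$ at $r$ equals $\xi\,(\Pr[R\ge r]+1/(2n))$. Suppose that the ball of a seed contains at least one of the two points with probability $p$. Then it contains exactly one with probability at most $\xi\rho(z,z')(p+1/(2n))$. Multiply this by the probability that no earlier ball contains either point, and sum over the seeds. The terms with $p$ add up to at most $\xi\rho(z,z')$, since they come from disjoint events. So do the terms with $1/(2n)$.
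\end{proof}

We need every request to have a reasonable probability of being the position of the hidden server. To this end, we mix the offline server with the guide. The \textit{offline path} is at $z_s$ at time $t$, where $s\le t$ is the last time with $i_s=i$, or $s=0$ if there is none. The path of a guide server is defined in the same way, using the last time at which that server covered the request.

Let $(x_t)$ be the offline path with probability $1-\eps$, and the path of a uniformly random guide server with probability $\eps$. This choice is independent of the requests and is not revealed. Put $\mu_t(z)=\Pr[x_t=z\mid\F_t]$ and $\eta=\eps/(2m)$. Then
\begin{equation}\label{eq:floor}
\mu_t(z_t)\ge2\eta\qquad\text{and}\qquad H:=\E\sum_t\rho(x_{t-1},x_t)\le\E[\OPT_i+3\eps G_i].
\end{equation}
Indeed, the offline path has length at most $\OPT_i+\eps G_i$, and the path of a guide server has length at most $2G_i$.

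\subsection{Construction}\label{sec:construction}

Let $D$ be the least integer with $(5/7)^D<2\eta$, and let $\gamma=1/128$. For every $\ell\in[D]$ we draw the following objects, all independently.
\begin{itemize}
\item A uniform shift $\beta_\ell\in[0,1)$. The \textit{$\ell$-scale} of a number $r>0$ is $j=\lfloor\log r+\beta_\ell\rfloor$, so that $2^{j-1}<r<2^{j+1}$.
\item For every $j\in\mathbb Z$, a partition $P_{\ell,j}$ as above with $\delta=\gamma2^j$. By Lemma~\ref{lem:partition}, it separates $z$ and $z'$ with probability at most $L\rho(z,z')/2^j$, where $L=O(\log(m/\eps))$.
\end{itemize}
We include these random choices in $\F_0$ for now, and fix them at the end. This does not affect $\mu_t$.

A \textit{node} is a sequence of at most $D$ labels $(j,s)\in\mathbb Z\times\{0,\ldots,T\}$ in which $j$ drops by at least $6$ at each step. The root is the empty sequence. If the last label of $v$ is $(j,s)$, then $\sz(v)=2^j$, and the \textit{ball} of $v$ is the ball of radius $\gamma2^j/2$ around $z_s$. The ball of the root is the whole space.

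Each node has a center $c_t(v)\in Z_t$ in its ball. It is initialized to $z_s$ when that point arrives, and to $z_0$ for the root. At time $t$ we compute regions $Q_t(v)\subseteq Z_t$ from the top down, starting with $Q_t(\rt)=Z_t$. We write $p_t(v)=\mu_t(Q_t(v))$. A node $v$ of depth $\ell$ is processed as follows.
\begin{enumerate}
\item Among the points $c\in Z_t$ in the ball of $v$, let $c_t(v)$ minimize
\begin{equation}\label{eq:median}
\sum_{z\in Q_t(v)}\mu_t(z)\,\rho(z,c)+\frac{p_t(v)}4\,\rho(c_{t-1}(v),c).
\end{equation}
Ties are broken in favor of the old center, and then by order of arrival.
\item If $\ell<D$, send every $z\in Q_t(v)\setminus\{c_t(v)\}$ to the region of the child with label $(j,s)$. Here $j$ is the $(\ell+1)$-scale of $\rho(z,c_t(v))$, and $s$ is the arrival time of the seed of the cell of $z$ in $P_{\ell+1,j}$.
\item If $v$ is not the root, it opens when $p_t(v)\ge2\eta$ and closes when $p_t(v)\le\eta$. Otherwise it keeps its status. Initially only the root is open.
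\end{enumerate}
The region of a node lies in its ball, which has diameter at most $\gamma\sz(v)$. So in step~2 a child of a non-root node $v$ has size at most $2\gamma\sz(v)=\sz(v)/64$, as required.

The nodes whose regions contain a point $z$ form a path from the root. We call it the \textit{address} of $z$ at time $t$. Let $y_t$ be the deepest open node on the address of $x_t$.

\begin{lemma}\label{lem:decay}
If $w$ is a child of $v$, then $p_t(w)\le\frac57\,p_t(v)$.
\end{lemma}

\begin{proof}
We may assume that $Q_t(w)$ contains a point $z'$. Let $c=c_t(v)$ and $r=\rho(z',c)>0$. The diameter of $Q_t(w)$ is at most $\gamma\sz(w)<2\gamma r\le r/8$. The point $z'$ was a candidate in~\eqref{eq:median}. By the triangle inequality,
\[\sum_{z\in Q_t(v)}\mu_t(z)\bigl(\rho(z,c)-\rho(z,z')\bigr)\le\frac{p_t(v)}4\,r.\]
The difference in parentheses is at least $3r/4$ on $Q_t(w)$ and at least $-r$ elsewhere. Hence $\frac34p_t(w)-(p_t(v)-p_t(w))\le\frac14p_t(v)$.
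\end{proof}

\begin{lemma}\label{lem:valid}
The open nodes form a subtree with at most $D/\eta$ non-root nodes. Conditions~1 and~2 of Definition~\ref{def:description} hold in the metric $\rho$. If $x_t=z_t$, then $c_t(y_t)=z_t$.
\end{lemma}

\begin{proof}
A child never has more probability than its parent. So the parent is open whenever the child opens, and the child is closed whenever the parent closes. Open nodes have probability greater than $\eta$, and regions of equal depth are disjoint. This proves the first claim.

Condition~1 is immediate. If $w$ is an open child of $v$, pick $z\in Q_t(w)$. Then $\rho(c_t(w),z)\le\gamma\sz(w)$ and $\rho(z,c_t(v))<2\sz(w)$, which gives condition~2.

Finally, by~\eqref{eq:floor}, every node on the address of $z_t$ has probability at least $2\eta$ and is open. By Lemma~\ref{lem:decay}, this address has depth less than $D$. So it ends at a node whose center is $z_t$.
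\end{proof}

\subsection{Cost Analysis}\label{sec:analysis}

Let $v_t^\ell$ be the node of depth $\ell$ on the address of $x_t$, whether it is open or not. If there is no such node, we write $v_t^\ell=\bot$ and treat sizes and distances involving $\bot$ as zero. Put $S_0=0$, and define
\begin{align*}
R_\ell&=\E\sum_t\rho\bigl(c_{t-1}(v_t^\ell),c_t(v_t^\ell)\bigr)&&(0\le\ell\le D),\\
S_\ell&=\E\sum_t\mathbf 1[v_t^\ell\ne v_{t-1}^\ell]\,\bigl(\sz(v_t^\ell)+\sz(v_{t-1}^\ell)\bigr)&&(1\le\ell\le D).
\end{align*}
Changes of address move the centers, and moving centers change the addresses one level deeper. The next two lemmas show that this feedback is damped.

\begin{lemma}\label{lem:R}
For $0\le\ell\le D$, we have $R_\ell\le4H+S_\ell/32$.
\end{lemma}

\begin{proof}
Let $\Phi_t=\rho(x_t,c_t(v_t^\ell))$, so that $\Phi_0=0$. Compare $c_t(v)$ with the candidate $c_{t-1}(v)$ in~\eqref{eq:median}, sum over the nodes of depth $\ell$, and take expectations. This gives
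\[\E\,\Phi_t+\tfrac14\,\E\,\rho\bigl(c_{t-1}(v_t^\ell),c_t(v_t^\ell)\bigr)\le\E\,\rho\bigl(x_t,c_{t-1}(v_t^\ell)\bigr).\]
If $v_t^\ell=v_{t-1}^\ell$, the distance on the right is at most $\Phi_{t-1}+\rho(x_{t-1},x_t)$. Otherwise it is at most $\gamma\sz(v_t^\ell)$, since both points lie in the ball of $v_t^\ell$. Summing over $t$ yields $R_\ell/4\le H+\gamma S_\ell$.
\end{proof}

\begin{lemma}\label{lem:S}
For $1\le\ell\le D$, we have $S_\ell\le S_{\ell-1}/64+9(H+R_{\ell-1})+2LH$.
\end{lemma}

\begin{proof}
The times with $v_t^{\ell-1}\ne v_{t-1}^{\ell-1}$ contribute at most $S_{\ell-1}/64$, because children are at least $64$ times smaller than their parents. Now consider a time with $v_t^{\ell-1}=v_{t-1}^{\ell-1}=v\ne\bot$. Put $a=\rho(x_{t-1},c_{t-1}(v))$ and $b=\rho(x_t,c_t(v))$. Then
\[|a-b|\le\rho(x_{t-1},x_t)+\rho(c_{t-1}(v),c_t(v)).\]
Condition on the requests, on the path $(x_t)$, and on the random choices with index less than $\ell$. These determine $v$, $a$ and $b$, and they are independent of $\beta_\ell$ and the partitions $P_{\ell,j}$. The contribution of time $t$ is always at most $2(a+b)$.

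If $\min\{a,b\}\le\max\{a,b\}/2$, this is at most $6|a-b|$. Otherwise $2(a+b)\le6\min\{a,b\}$, and the $\ell$-scales of $a$ and $b$ differ with probability at most $|a-b|/(\min\{a,b\}\ln2)$. This event contributes at most $9|a-b|$ in expectation. If both scales equal $j$, the node changes only if $P_{\ell,j}$ separates $x_{t-1}$ from $x_t$. This contributes at most $2\cdot2^j\cdot L\rho(x_{t-1},x_t)/2^j$. Summing over $t$ proves the lemma.
\end{proof}

It remains to pay for opening and closing nodes. We use the argument behind Doob's upcrossing inequality.

\begin{lemma}\label{lem:flip}
Let $w$ be a non-root node, and let $I_t=\mathbf 1[x_t\in Q_t(w)]$. Then
\[\E\sum_tI_t\cdot\mathbf 1[w\text{ opens or closes at time }t]\le3\,\E\sum_t|I_t-I_{t-1}|.\]
\end{lemma}

\begin{proof}
Write $p_t=p_t(w)=\E[I_t\mid\F_t]$. Let $P^+$ and $P^-$ be the sums of $p_t$ over the times at which $w$ opens and closes, respectively. The left side equals $\E[P^++P^-]$. Every closing is preceded by its own opening, so $P^-\le P^+/2$. Hence $P^++P^-\le3(P^+-P^-)$.

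Let $\chi_t$ indicate that $w$ is closed at time $t$. Since $p_0=0$, telescoping over the closed stretches gives $P^+-P^-\le\sum_t\chi_{t-1}(p_t-p_{t-1})$. As $\chi_{t-1}$ is determined by $\F_{t-1}$, the expectation of this sum is $\E\sum_t\chi_{t-1}(I_t-I_{t-1})$.
\end{proof}

\lemdescribe*

\begin{proof}
Lemmas~\ref{lem:R} and~\ref{lem:S} give $S_\ell\le S_{\ell-1}/2+(45+2L)H$. Hence $S_\ell$ and $R_\ell$ are $O(LH)$ for every $\ell$. The expected drift is at most $\sum_\ell R_\ell$. A node enters or leaves $A_t$ only if it enters or leaves the address of $x_t$, or if it opens or closes while on that address. By Lemma~\ref{lem:flip}, the expected switching cost is thus at most $4\sum_\ell S_\ell$. Altogether the expected cost is $O(DLH)$.

Now condition on the event that $(x_t)$ is the offline path. This event has probability at least $1/2$ and is independent of the requests and the random choices. So the expected cost at most doubles. Fix the shifts and radii so that the cost is at most its expectation, and project the centers to $M_i$. By Lemma~\ref{lem:valid} this is a $(D,\lceil D/\eta\rceil)$-description, and~\eqref{eq:floor} gives the bound on its cost.
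\end{proof}

\section{Following a Hidden Code}\label{sec:follow}

In this section we prove Lemma~\ref{lem:follow}. By a \textit{prefix} we mean a proper prefix of a code that occurs in the scenario. The \textit{successors} of a prefix $v$ are $\stp$ and the symbols that follow $v$ in such codes. For a sequence of symbols $v$, let $\nu_t(v)$ be the probability, given $\F_t$, that $\pi_t$ begins with $v$. Put
\[\theta_u=|u|/\Lambda,\qquad\delta_u=K^{-|u|},\qquad\kappa=1+1/\Lambda.\]

\subsection{Algorithm}

Every prefix $v$ keeps an adapted distribution $q_t(v,\cdot)$ on its successors. Initially it is concentrated on $\stp$. If $\nu_t(v)=0$, the distribution does not change at time $t$. Otherwise let $p(u)=\nu_t(vu)/\nu_t(v)$, and update it in two steps.
\begin{enumerate}
\item Lower every entry $q(v,u)$ that exceeds $\max\{0,\ \kappa(1+2\theta_u)p(u)-\delta_u\}$ to this value.
\item Give the removed mass to entries with $q(v,u)<\kappa p(u)-\delta_u$, without raising any of them above this value.
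\end{enumerate}
There is enough room in step~2, because sparsity gives $\sum_{u:\,p(u)>0}(\kappa p(u)-\delta_u)\ge1$. No entry is both lowered and raised. After the update,
\begin{equation}\label{eq:dominate}
q_t(v,u)\le\kappa(1+2\theta_u)\,p(u).
\end{equation}

Every prefix also keeps a random \textit{pointer} with distribution $q_t(v,\cdot)$. A pointer at $u$ stays there with probability $\min\{1,q_t(v,u)/q_{t-1}(v,u)\}$. Otherwise it moves to an entry that was raised, chosen in proportion to the increase. Given the requests, the pointers of different prefixes are independent. The code $\tau_t$ is obtained by following the pointers from the empty prefix.

\subsection{Competitive Analysis}

For a code $\pi=(u_1,\ldots,u_n)$, write $v_a=(u_1,\ldots,u_{a-1})$. We use the nonnegative potential
\[\Psi(q,\pi)=\sum_{a=1}^n\Biggl[\ \sum_u\frac{\sz(u)}{\theta_u}\,q(v_a,u)+\kappa(1+\theta_{u_a})\frac{\sz(u_a)}{\theta_{u_a}}\ln\frac2{q(v_a,u_a)+\delta_{u_a}}\Biggr].\]
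Note that $\Psi(q_0,\pi_0)=0$.

\begin{lemma}\label{lem:lipschitz}
For all $q$ and all codes $\pi',\pi$ of the scenario, $\Psi(q,\pi)-\Psi(q,\pi')\le O(\Lambda\log K)\cdot\dist(\pi',\pi)$.
\end{lemma}

\begin{proof}
Suppose that the codes first differ at position $a_0$. The earlier terms cancel, and so does the inner sum at position $a_0$. The remaining terms of $\pi'$ are nonnegative. In $\pi$, the logarithmic term at a position $a$ is at most $4\Lambda\ln(2K)\sz(u_a)$. For $a>a_0$, the inner sum is at most $\Lambda\sz(u_{a-1})$. Sizes decrease geometrically, and $\sz(u_{a_0})\le\dist(\pi',\pi)$.
\end{proof}

\begin{lemma}\label{lem:drop}
Let $V_t=\sum_v\nu_t(v)\sum_u\sz(u)\,|q_t(v,u)-q_{t-1}(v,u)|$. Then
\[\E[\Psi(q_{t-1},\pi_t)-\Psi(q_t,\pi_t)\mid\F_t]\ge V_t/3.\]
\end{lemma}

\begin{proof}
The function $q\mapsto\E[\Psi(q,\pi_t)\mid\F_t]$ is a sum of functions of the single entries $q(v,u)$. Its derivative in such an entry is
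\[\nu_t(v)\,\frac{\sz(u)}{\theta_u}\left(1-\frac{\kappa(1+\theta_u)p(u)}{q(v,u)+\delta_u}\right).\]
While the entry is being lowered, the factor in parentheses is at least $\theta_u/(1+2\theta_u)\ge\theta_u/3$. While it is being raised, this factor is at most $-\theta_u$.
\end{proof}

\lemfollow*

\begin{proof}
A code has at most $\Lambda$ symbols, and their values $\theta_u$ add up to at most $1$. Multiply~\eqref{eq:dominate} along a prefix or a code $v$. This shows that, given $\F_t$, the code $\tau_t$ begins with $v$ with probability at most $\kappa^\Lambda e^2\nu_t(v)\le e^3\nu_t(v)$. If $\nu_t(v)=0$, the product already vanishes at the first symbol with $p(u)=0$. This proves the first claim.

If $\tau_t\ne\tau_{t-1}$, then the pointer at their longest common prefix has moved. Their distance is at most the sum of the sizes of its old and new targets. For a fixed prefix $v$, the expectation of this sum over the moves of its pointer is $\sum_u\sz(u)|q_t(v,u)-q_{t-1}(v,u)|$. Whether $\tau_t$ begins with $v$ depends only on the pointers of shorter prefixes. Therefore
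\[\E[\dist(\tau_{t-1},\tau_t)\mid\F_t]\le e^3V_t.\]
Finally, Lemma~\ref{lem:drop}, the identity $\Psi(q_0,\pi_0)=0$ and the nonnegativity of $\Psi$ give
\[\frac13\,\E\sum_tV_t\le\E\sum_t\bigl(\Psi(q_{t-1},\pi_t)-\Psi(q_{t-1},\pi_{t-1})\bigr).\]
Lemma~\ref{lem:lipschitz} completes the proof.
\end{proof}

\section{Concluding Remarks and Open Problems}

We have determined the randomized competitive ratio of weighted $k$-server up to a power of $\log W$, for all $W$ between a polynomial and a doubly exponential function of $k$. Up to powers of $\log k$ and $\log\log W$, the correct exponent of $\log W$ lies between $1$ and $4$. Finding it would show whether general metrics are harder than uniform ones in this range. For $W<k^6$, it remains to determine where the ratio passes from $O(W\log^2k)$ to roughly $k$.

Our algorithm is obtained from minimax and compactness, and we make no claim about its running time. An efficient algorithm with ratio $\poly(k,\log W)$ would be of clear interest.

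Finally, the proof uses the bound on the weights only to obtain affordable guides. One could try to replace the guides by processes that cover only the requests for which a server is really needed. This might give weight-independent bounds far below a tower on metrics such as weighted stars.

\appendix

\section{The Lower Bound}\label{sec:lower}

We use light servers to test whether a given set contains a heavy server. The test is a variant of the recursive constructions in~\cite{BEK17,AC21}. With such tests we confine the heavy servers to the words of an error-correcting code, so that every wrong guess forces many of them to move. Hwang~\cite{Hwa26} similarly hides a solution among well-separated solutions of a constraint system.

\begin{fact}[Gallager~\cite{Gal63}]\label{fact:ldpc}
There are constants $\alpha>0$ and $c$ such that, for every large $h$, some linear code $C\subseteq\mathbb F_2^h$ has dimension and minimum distance at least $\alpha h$, and is defined by at most $h$ parity checks on at most $c$ coordinates each.
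\end{fact}

Let $n_0=\lfloor k/4\rfloor+1$, and let $n_\ell=a_\ell(b_\ell+1)$, where $a_\ell=\lceil n_{\ell-1}/2\rceil+1$ and $b_\ell=\lfloor n_{\ell-1}/2\rfloor$. Then $n_{\ell-1}^2/4\le n_\ell\le n_{\ell-1}^2$, and hence $n_\ell\ge2^{2^\ell}$ for large $k$. Let $s\ge0$ be the largest integer with $n_s^{6(s+1)}\le W$. Put $n=n_s$, $\beta=n^6$ and $V=\beta^{s+1}\le W$. We have $s\le\log\log W\le k/4$. The maximality of $s$ gives
\begin{equation}\label{eq:n}
\log n\ge\frac{\log W}{12(s+2)}=\Omega\Bigl(\frac{\log W}{\log\log W}\Bigr).
\end{equation}
We take $n_0-1$ servers of weight $1$ and one server of each weight $\beta,\beta^2,\ldots,\beta^s$. The remaining $h\ge k/2$ servers have weight $V$, and we call them \textit{heavy}.

For a set $P$ of $n_\ell$ points, we define a request sequence $\Gamma_\ell(P)$ that consists of $\beta$ rounds. A round of $\Gamma_0(P)$ requests every point of $P$. For $\ell\ge1$ we use the set system of~\cite{BEK17}. Identify $P$ with $[a_\ell]\times\{0,\ldots,b_\ell\}$, and let
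\[P_x=\{(x',0):x'\ne x\}\cup\{(x,1),\ldots,(x,b_\ell)\}\qquad(x\in[a_\ell]).\]
Each $P_x$ has $n_{\ell-1}$ points, and every point is missed by some $P_x$. Every point $p\in P$ also has a \textit{partner} such that each $P_x$ contains $p$ or its partner. For $(x,0)$ take $(x,1)$, and for $(x,y)$ with $y\ge1$ take $(x,0)$. A round of $\Gamma_\ell(P)$ runs $\Gamma_{\ell-1}(P_x)$ for every $x$.

\begin{lemma}\label{lem:test}
Let $0\le\ell\le s$.
\begin{enumerate}
\item If no server of weight at least $\beta^{\ell+1}$ is ever in $P$ during $\Gamma_\ell(P)$, then serving it costs at least $\beta^{\ell+1}$.
\item If such a server stays at a point of $P$, then the lighter servers can serve $\Gamma_\ell(P)$ at cost at most $\beta^\ell n_\ell^2$, from any positions.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\ell=0$, the first claim holds because $n_0-1$ servers must move in every round. For the second, they cover the rest of $P$ at cost at most $n_0-1$.

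Let $\ell\ge1$. In each round, the server of weight $\beta^\ell$ either moves or stays outside some $P_x$. By induction, the round costs at least $\beta^\ell$ in both cases. For the second claim, send this server to the partner of the occupied point. By induction, the total cost is at most $\beta^\ell+\beta a_\ell\cdot\beta^{\ell-1}n_{\ell-1}^2$. This is at most $\beta^\ell n_\ell^2$, because $a_\ell\ge4$ and $n_\ell>a_\ell n_{\ell-1}/2$.
\end{proof}

\thmlower*

\begin{proof}
Take $C$ from Fact~\ref{fact:ldpc}, and let $a=\lfloor\log(n/c)\rfloor$. The metric contains the blocks $\{i\}\times\mathbb F_2^a$ for $i\in[h]$. A placement of one heavy server in each block spells $a$ binary words of length $h$.

A \textit{clause} is a set of at most $n$ points, which is satisfied if it contains a heavy server. A prescribed value of one bit is a clause, namely half of a block. A parity check on one word is a conjunction of at most $2^c$ clauses, each a union of at most $c$ half-blocks. We pad every clause to size $n$ with new points of its own.

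The \textit{base list} contains every block twice, with different paddings, together with the clauses of all parity checks on all $a$ words. Suppose that the $h$ heavy servers satisfy it. The first copies of the blocks are disjoint, and so are the second copies. Thus every heavy server lies in a first copy and in a second copy, and is not on a padding point. It follows that the heavy servers spell an element of $C^a$.

Let $I$ be a set of $\dim C$ coordinates whose values determine a codeword. The input consists of independent phases. A phase draws a uniform element of $C^a$, so that its $a|I|$ bits in the coordinates $I$ are independent and uniform. Stage $0$ uses the base list. Each of the next $a|I|$ stages adds to the list the clause prescribing one more of these bits. A stage consists of $h$ \textit{passes}, and a pass runs $\Gamma_s(P)$ for every clause $P$ on the current list.

The offline solution moves its heavy servers to the chosen element of $C^a$, at cost at most $hV$. A phase contains $O(a^2h^3)$ sequences $\Gamma_s(P)$. By Lemma~\ref{lem:test}, each then costs at most $\beta^sn^2=V/n^4$. Since $a\le n$ and $h\le4n$, the phase costs $O(hV)$ in total.

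Now consider a deterministic online algorithm. Call a stage \textit{cheap} if one of its passes costs less than $V$. No heavy server moves during such a pass. By Lemma~\ref{lem:test}, the heavy servers then spell an element of $C^a$ that agrees with all bits revealed so far. A stage that is not cheap costs at least $hV$.

Consider two consecutive stages. If the first is cheap, then with probability $1/2$ the new bit contradicts the element spelled in its first such pass. In that case, either the second stage is not cheap, or one of the $a$ codewords changes and at least $\alpha h$ heavy servers move. So the two stages cost at least $\alpha hV/2$ in expectation. A phase contains at least $\alpha ah/2$ disjoint pairs of consecutive stages, and hence costs $\Omega(ah^2V)$.

By Yao's principle, every randomized algorithm has ratio $\Omega(ah)=\Omega(k\log n)$. The theorem follows from~\eqref{eq:n}.
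\end{proof}

\begin{remark}\label{rem:det}
A standard adversary argument, in the style of~\cite{FR94}, shows that Theorem~\ref{thm:upper} needs randomization. Take $2h$ points of a uniform metric, $h$ servers of weight $W=\binom{2h}h$, and $h-1$ servers of weight $1$. Repeatedly choose a set $P$ of $h$ points that contains no heavy server of the deterministic algorithm, and request its points in $W$ rounds. This costs the algorithm at least $W$. Only one set of $h$ points misses $P$. So for any $W-1$ consecutive choices, some placement of the heavy servers meets them all, and the offline cost is at most $2hW$. The deterministic ratio is thus $\Omega(W/\log W)$ with $k=O(\log W)$, while Theorem~\ref{thm:upper} gives a randomized ratio polylogarithmic in $W$.
\end{remark}

\end{document}
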